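\documentclass[letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Contact projective geometry and curved Lie balls]{Contact projective geometry in dimension three\\ and curved Lie balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Stein domains of dimension $3$ bounded, like the Lie ball, by a $2$-nondegenerate hypersurface of Levi rank one together with a totally real edge. In the real-analytic category we prove that these \emph{curved Lie balls} correspond exactly to the closed contact projective $3$-manifolds whose geodesics are closed and satisfy a convexity condition. Proper holomorphic maps extend across the boundary and correspond to contact projective coverings. No closeness to the flat model is assumed.

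The W\"unschmann invariant vanishes only for finite quotients of the Lie ball. On the other hand, the polynomial hull of every small analytic perturbation of the Lie sphere in $\C^3$ is the closure of a curved Lie ball. This gives an infinite-dimensional family of non-flat contact projective structures on $\R\PP^3$ with all geodesics closed, and it accounts for all analytic deformations of the flat one within this class.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our main theorem identifies two classes of real-analytic objects, described precisely in Definitions~\ref{d-ball} and~\ref{d-blaschke}. A \emph{curved Lie ball} is a normal Stein domain of dimension $3$ bounded by a $2$-nondegenerate hypersurface of Levi rank one, which is fibred by its Levi leaves and closes up along a totally real edge with convex tangent cones. A \emph{Blaschke manifold} is a closed cooriented contact projective $3$-manifold whose geodesics are closed and determine convex cones on the space of geodesics, as the Legendrian lines of $\R\PP^3$ do.

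\begin{theorem}\label{main}
{\bf (1)} The space of Levi leaves of a curved Lie ball $\Omega$ is a Blaschke manifold $N$, whose space of geodesics is the edge of $\Omega$.

\smallskip\noindent{\bf (2)} Every Blaschke manifold arises in this way.

\smallskip\noindent{\bf (3)} Every proper holomorphic map $\Omega\to\Omega'$ between curved Lie balls extends holomorphically across $\partial\Omega$, is unbranched near $\partial\Omega$, and induces a local isomorphism $N\to N'$. Every local isomorphism $N\to N'$ is induced by exactly one proper holomorphic map.

\smallskip
In particular, biholomorphism classes of curved Lie balls are in bijection with isomorphism classes of Blaschke manifolds.
\end{theorem}

The next two theorems locate the flat members of this class and produce curved ones. We write $\LL\subset\C^3$ for the Lie ball and $S_0$ for its edge, the Lie sphere.

\begin{theorem}\label{rigid}
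Every Blaschke manifold $N$ has finite fundamental group. For the corresponding domain $\Omega$, the following are equivalent:
{\rm (i)} the tangent cones along the edge are quadratic;
{\rm (ii)} the W\"unschmann invariant of $N$ vanishes;
{\rm (iii)} $\Omega\cong\LL/\Gamma$ for a finite group $\Gamma$ of automorphisms of $\LL$.
\end{theorem}

\begin{theorem}\label{deform}
{\bf (1)} If a real-analytic submanifold $S\subset\C^3$ is close enough to $S_0$ in the $C^\infty$ topology, then its polynomial hull is the closure of a curved Lie ball with edge $S$, and $N$ is diffeomorphic to $\R\PP^3$.

\smallskip\noindent{\bf (2)} In any analytic one-parameter family of Blaschke manifolds starting at the flat $\R\PP^3$, all members with small parameter are obtained from {\bf (1)}.

\smallskip\noindent{\bf (3)} The set of isomorphism classes so obtained contains the set of centrally symmetric analytic surfaces near the unit sphere of $\R^3$, taken modulo linear equivalence. Only ellipsoids give flat structures.
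\end{theorem}

Our starting point is the paper of Merker and Nurowski~\cite{MN}. They show that a $2$-nondegenerate para-CR $5$-manifold of Levi rank one defines contact projective geometries in dimension $3$ when its mixed invariant $2G_{ppp}+G_{pp}H_{rr}$ vanishes. On the CR side, Makhmali and Sykes~\cite{MS} discuss the $2$-nondegenerate structures carried by twistor bundles of contact projective $3$-manifolds. These results are local, as is the solution of the equivalence problem~\cite{IZ}. In Theorem~\ref{main} no invariant is assumed to vanish. The global shape of the boundary forces a contact projective structure to appear, and this structure is a complete invariant of the domain.

The closest global work is that of LeBrun and Mason~\cite{LM1,LM2}, who relate Zoll projective surfaces to totally real surfaces in $\C\PP^2$. From them we take the idea of collapsing closed geodesics in the boundary of a disc bundle, and the reflection argument producing a cubic polynomial. Their twistor space is a closed complex surface. Ours is a singular real hypersurface, which has to be filled. They prove that Zoll projective structures on $\R\PP^2$ are flat; Theorem~\ref{deform} shows that the contact analogue on $\R\PP^3$ fails. Hulls of perturbed tori and spheres were determined in \cite{Be,GW}. For $\Omega=\Omega'=\LL$, Theorem~\ref{main}(3) recovers the known fact that proper self-maps are automorphisms~\cite{HN}.

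Two limitations should be stated. The filling argument uses real analyticity, and we do not treat $C^\infty$ structures. Also, a curved Lie ball may have finitely many singular points. Quotient singularities do occur (Example~\ref{model}), and we do not decide whether others can.

Before the proofs, we set out what is needed about:

\smallskip\noindent{\bf (a)} Levi degenerate hypersurfaces in dimension $5$ and their behaviour at an edge (Section~\ref{s-cr});

\smallskip\noindent{\bf (b)} contact projective structures viewed as 3\textsuperscript{rd} order ODEs (\cite{Ch,Fo,GN}; Section~\ref{s-ode}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degenerate $5$-Dimensional CR Structures with an Edge}\label{s-cr}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All real manifolds, bundles and geometric structures are real-analytic. Auxiliary objects such as metrics and cut-off functions are only smooth. We abbreviate `plurisubharmonic' to `psh', put $d^c=i(\bar\partial-\partial)$, and write $a\asymp b$ when $a/b$ stays between two positive constants.

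Let $M$ be a real hypersurface in a complex $3$-manifold, with Levi form of constant rank $1$. The Levi kernel integrates to a foliation by complex curves. If $\pi\colon M\to N$ is the projection to a local leaf space, then the complex tangent bundle is $T^cM=(d\pi)^{-1}\cC$ for a contact distribution $\cC$ on $N$. The map
\begin{equation}\label{gauss}
\mathsf G\colon M\longrightarrow \PP(\cC\otimes\C)\setminus\PP(\cC),\qquad \mathsf G(m)=d\pi(T^{0,1}_mM),
\end{equation}
is holomorphic on each leaf. The usual bracket condition for \emph{$2$-nondegeneracy} says precisely that its derivative along the leaves is nowhere zero; see~\cite{SZ} for this point of view.

\begin{example}\label{model}{\bf [Model]}
In the space $\C^3$ of symmetric $2\times2$ matrices, the Lie ball is
\[
\boxed{\LL=\{Z:\ I-Z\bar Z>0\}}\,.
\]
Its edge $S_0$ consists of the unitary symmetric matrices. The rest of $\partial\LL$ is the disjoint union of the discs
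\begin{equation}\label{discs}
\zeta\longmapsto U\begin{pmatrix}1&0\\0&\zeta\end{pmatrix}U^{T},\qquad |\zeta|<1,\quad U\in U(2).
\end{equation}
Such a disc is determined by the first column of $U$ up to sign, so the leaf space is $\R\PP^3$. Near each point of $S_0$, a Cayley transform identifies $\LL$ with the tube over the cone of positive definite matrices. A finite group of scalars acts freely on $S_0$ and on the set of discs, so the quotient of $\LL$ by it has the same kind of boundary. This quotient is singular at the origin if the group is nontrivial.\qed
\end{example}

Let $S$ be a compact totally real $3$-manifold in a complex $3$-manifold $X$. Using an analytic tubular neighbourhood, write points near $S$ as $(s,y)$ with $y\in T_sS$, the curve $\tau\mapsto(s,\tau y)$ having initial velocity $Jy$. The \emph{blow-up} of $X$ along $S$ is the manifold with boundary obtained by passing to polar coordinates $(s,y/|y|,|y|)$, for an analytic norm. Its boundary is the bundle of rays in $TS$.

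An \emph{oval} is an embedded closed curve in an affine chart of a real projective plane, with nowhere vanishing curvature. An open convex cone in $\R^3$ containing no line is \emph{strongly convex} if its boundary projects to an oval.

\begin{definition}\label{d-ball}
An \emph{admissible boundary} in $X$ is a compact set $B=S\sqcup M$, with a chosen side $X^+$ near $B$, such that:
\begin{itemize}
\item[i)] $S$, the \emph{edge}, is a closed totally real $3$-manifold, and $M$ is a connected two-sided $2$-nondegenerate hypersurface of Levi rank $1$;
\item[ii)] the closure $\hM$ of $M$ in the blow-up is an analytic hypersurface transverse to the boundary. Over $s\in S$ it consists of the rays of $\partial K_s$, for an analytic family of strongly convex cones $K_s\subset T_sS$, and the rays of $K_s$ lie on the side $X^+$;
\item[iii)] the Levi leaves are the interiors of the fibres $\Delta_q$ of a fibre bundle $\pi\colon\hM\to N$.
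\end{itemize}
A \emph{curved Lie ball} is a connected normal Stein open set $\Omega$, relatively compact in a $3$-dimensional complex space which is smooth along $\partial\Omega$, such that $\partial\Omega$ is an admissible boundary with $\Omega$ as its chosen side.
\end{definition}

We denote by $b\colon\hM\to X$ the blow-down map, and we put $\delta=\dist(\cdot,B)$ and $d_S=\dist(\cdot,S)$.

Near $s\in S$ we use holomorphic charts $w=u+iy$ in which $S=\{y=0\}$. Condition ii) has two consequences. First, let $u_j\to s$ in $S$ and $\epsilon_j\downarrow0$. Then the dilated sets $(X^+-u_j)/\epsilon_j$ converge to the tube $T_s=\R^3+iK_s$, and for the Euclidean metric of the chart
\begin{equation}\label{scale}
\epsilon_j^{-1}\,\delta(u_j+\epsilon_j\xi)\longrightarrow\dist(\im\xi,\partial K_s)\qquad\text{locally uniformly in }\xi .
\end{equation}

Second, $M$ has a defining function $\rho=|y|\,g(u,y/|y|,|y|)$, negative on $X^+$, where $g$ is an analytic defining function of $\hM$. Put $\rho_0=|y|\,g(u,y/|y|,0)$. The functions on the left below extend analytically to the blow-up, with the boundary values shown on the right:
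\begin{equation}\label{levi}
2i\,\frac{\partial\rho}{\partial w_j}\longrightarrow\frac{\partial\rho_0}{\partial y_j},\qquad\qquad
4|y|\,\frac{\partial^2\rho}{\partial w_j\partial\bar w_k}\longrightarrow|y|\,\frac{\partial^2\rho_0}{\partial y_j\partial y_k}.
\end{equation}
So $T^cM$ and the rescaled Levi form extend to $\hM$. By strong convexity, at a boundary ray $\R_+y$ this form is nonnegative of rank $1$, with kernel $\C y$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometry of Closed Contact Geodesics}\label{s-ode}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $(N,\cC)$ be a cooriented contact $3$-manifold, $\theta$ a positive contact form, and $\pi\colon F=\PP(\cC)\to N$ the bundle of contact directions. Take local coordinates with $\cC=\ker(dz-p\,dx)$, and the fibre coordinate $r=dp/dx$. A family of Legendrian curves, one in each contact direction, is given by an ODE $z'''=H(x,z,z',z'')$. Equivalently, it is given by a line field $\cD$ on $F$, spanned where $r\ne\infty$ by
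\begin{equation}\label{D}
D=\partial_x+p\,\partial_z+r\,\partial_p+H\,\partial_r .
\end{equation}
The family is a \emph{contact projective structure} exactly when the Chern invariant $H_{rrrr}$ vanishes \cite{Fo,GN,MN}, and its curves are then called \emph{geodesics}. In the coordinate $\tilde r=1/r$ we have
\begin{equation}\label{infty}
\tilde rD=\tilde r(\partial_x+p\,\partial_z)+\partial_p-\tilde r^{3}H\,\partial_{\tilde r}.
\end{equation}
Hence, for a contact projective structure, $\cD$ extends holomorphically to the \emph{whole} $\C\PP^1$-bundle $F_\C=\PP(\cC_\C)$ over a small complexification $N_\C$ of $N$.

Suppose that the leaves of $\cD$ are the fibres of a circle bundle $\nu\colon F\to S$. We then have the double fibration
\[
N\ \xleftarrow{\ \ \pi\ \ }\ F\ \xrightarrow{\ \ \nu\ \ }\ S .
\]
A point $m\in F$ with $s=\nu(m)$ determines a line $\ell(m)=d\nu(\ker d\pi_m)\subset T_sS$, and a covector $\theta_m\in T_s^*S$ whose pull-back at $m$ is $\pi^*\theta$. Along a leaf of $\cD$, the first two derivatives of $d\nu(\partial_r)$ are the images of
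\[
[D,\partial_r]=-\partial_p-H_r\partial_r,\qquad [D,[D,\partial_r]]\equiv\partial_z \mod(\partial_p,\partial_r).
\]
So $\ell\colon\nu^{-1}(s)\to\PP(T_sS)$ is an immersed closed curve without inflection points, and its tangent line at $\ell(m)$ is $\ker\theta_m$.

\begin{definition}\label{d-blaschke}
A \emph{Blaschke manifold} is a closed connected cooriented contact projective $3$-manifold such that the leaves of $\cD$ are the fibres of a circle bundle $\nu\colon F\to S$, and $\ell$ embeds each fibre as an oval. A \emph{local isomorphism} is a local diffeomorphism $N\to N'$ preserving the cooriented contact distribution and the geodesics. An \emph{analytic family} is one in which the double fibration depends analytically on the parameter.
\end{definition}

On a Blaschke manifold each oval bounds the strongly convex cone
\[
K_s=\{y\in T_sS:\ \theta_m(y)>0\ \text{ for all }m\in\nu^{-1}(s)\}.
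\]
We shall use two classical facts \cite{Ch,GN}. The curves $\ell$ are conics if and only if the W\"unschmann invariant
\[
9D^2H_r-27DH_p-18H_rDH_r+18H_pH_r+4H_r^3+54H_z
\]
vanishes. If both this invariant and $H_{rrrr}$ vanish, the structure is \emph{flat}: it is locally modelled on $\R\PP^3$ with its Legendrian lines and the group $PSp(4,\R)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundaries of Curved Lie Balls as 3\textsuperscript{rd} Order ODEs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following statement contains part {\bf (1)} of Theorem~\ref{main}.

\begin{theorem}\label{toODE}
The leaf space $N$ of an admissible boundary is a Blaschke manifold. The map~\eqref{gauss} identifies $\hM$ with one of the two closed disc bundles bounded by $F$ in $\PP(\cC\otimes\C)$. Under this identification $\nu=b|_F$, and the two meanings of $K_s$ agree.
\end{theorem}

\begin{proof}
\emph{Step 1: $b$ immerses each $\Delta_q$ up to the boundary.} By~\eqref{levi}, the Levi kernel extends to an analytic line subbundle of $b^*TX$. Take a local section of it whose boundary value is the real vector $y/|y|\in TS$. Its components along the $\partial/\partial y_j$ are $O(|y|)$. It therefore lifts to an analytic vector field on $\hM$, tangent both to the fibres $\Delta_q$ and to $\partial\hM$. Thus $db$ maps $T\partial\Delta_q$ onto $\R y$. It maps an inward vector of $\Delta_q$ to a vector not tangent to $S$, which proves the claim. In particular $\Delta_q$ is a bordered Riemann surface.

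\smallskip
\emph{Step 2: extension of $\mathsf G$.} Choose local coordinates $(q,\zeta)$ on $\hM$ with $\zeta$ holomorphic on the fibres. The map $b$ is analytic, and holomorphic in $\zeta$, so it extends holomorphically to an open set of $\C^4$. The extension is a submersion along $\hM$, because both $TM$ and $TS$ span $TX$ over $\C$. Its kernel is a holomorphic line field $\cD$, nowhere tangent to the fibres by Step~1.

At interior points, a complex tangent vector of $M$ has type $(0,1)$ exactly when it kills the components of $b$. Hence $d\pi(\cD)=\mathsf G$. At boundary points $\cD$ contains the tangent to the fibre of $b\colon\partial\hM\to S$. So $\mathsf G$ extends holomorphically across $\partial\Delta_q$, with values in the real circle $\PP(\cC_q)$ there.

\smallskip
\emph{Step 3: the leaves are discs.} The map $\mathsf G$ sends the interior of $\Delta_q$ into one open hemisphere of $\PP(\cC_q\otimes\C)$, and $\partial\Delta_q$ into the equator. It has no interior critical point, by $2$-nondegeneracy, and no boundary critical point, by the Hopf lemma. It is therefore a covering of the closed hemisphere, hence an isomorphism.

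\smallskip
\emph{Step 4: the Chern invariant vanishes.} We may now take $\zeta=r$. Then $\cD$ is spanned by a field~\eqref{D}. For fixed real $(x,z,p)$, the function $H$ is holomorphic on a closed half-plane, and it is real on the real axis by Step~2. Since $\cD$ is regular and not vertical at $r=\infty$, formula~\eqref{infty} gives $H=O(|r|^3)$. By Schwarz reflection and Liouville's theorem,
\[
\boxed{H_{rrrr}\equiv0}\,.
\]

The leaves of $\cD$ in $F$ are the fibres of $b|_F$. By Step~1, $\ell$ sends the boundary ray $\R_+y$ to the line $\R y$. So it embeds each fibre as the oval of $\partial K_s$. Finally, we coorient $\cC$ by requiring $\theta_m>0$ on $K_s$. This is consistent because the circles $\partial\Delta_q$ are connected.
\end{proof}

Two questions remain.

\smallskip\noindent{\bf Q1.} \emph{Can an arbitrary Blaschke manifold be filled in by a Stein space?}

\smallskip\noindent{\bf Q2.} \emph{Does the complex structure of the interior determine the Blaschke manifold?}

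\smallskip\noindent They are answered in the next two sections.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{3\textsuperscript{rd} Order ODEs as Boundaries of Stein Spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first construct a neighbourhood of the future boundary. The device is the Reeb flow at imaginary times, in the spirit of the adapted complex structures of~\cite{LS}. It also supplies a psh defining function.

\begin{proposition}\label{germ}
Every Blaschke manifold is the leaf space of an admissible boundary $B\subset X$, unique up to a side-preserving biholomorphism of neighbourhoods of $B$. A local isomorphism $N\to N'$ induces a local biholomorphism near $B$, which sends $S$, $M$, $X^+$ to $S'$, $M'$, $X'^+$.
\end{proposition}

\begin{proof}
\emph{Step 1: a neighbourhood of $M$.} Choose a nonvanishing $\pi$-vertical field $V$ on $F$ such that $a(m):=d\nu(V_m)$ lies in $\partial K_{\nu(m)}$. Let $\hM\subset F_\C|_N$ be the closed disc bundle into which $JV$ points, and let $M$ be its interior. Let $\tau$ be an analytic boundary defining function on $\hM$, positive on $M$. Rescale $V$ so that $d\tau(JV)=1$.

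The Reeb field of $\theta$ lifts to a field $R$ on $F$, which extends holomorphically to $F_\C$. Let $\Phi$ be its complex flow. For small $t_0$ define
\[
\Psi\colon\hM\times(-t_0,t_0)\to F_\C,\qquad\Psi(m,t)=\Phi_{it}(m).
\]
We also write $\theta$ for the holomorphic extension of $\pi^*\theta$. The flow preserves $\theta$ and $\theta(R)=1$, so
\begin{equation}\label{pull}
\Psi^*\theta=\theta+i\,dt .
\end{equation}

On $Y=M\times(-t_0,t_0)$, the map $\Psi$ is transverse to $\cD$. Indeed, suppose $d\Psi(v)\in\cD$. Since $\theta$ kills $\cD$, equation~\eqref{pull} gives $dt(v)=0$. The projection of $v$ to $TN$ is then a real vector on the non-real complex line $m$, so it is zero. Thus $d\Psi(v)$ is vertical and lies in $\cD$, whence $v=0$.

So the local holomorphic quotients of $F_\C$ by $\cD$ give $Y$ the structure of a complex $3$-manifold. The fibres of $M\times\{t\}\to N$ are complex curves. The form~\eqref{pull} has type $(1,0)$ on $Y$, which means that
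\begin{equation}\label{MA}
\boxed{d^c(-t)=\theta,\qquad dd^c(-t)=d\theta}\,.
\end{equation}
Hence $M=\{t=0\}$ has Levi rank $1$, with the fibres as Levi leaves. Its map~\eqref{gauss} is the identity, so it is $2$-nondegenerate.

\smallskip
\emph{Step 2: attaching the edge.} The map $\nu$ extends near $F$ to a holomorphic submersion into a complexification $S_\C$, with kernel $\cD$. Use collar coordinates $(m,\tau)$, $m\in F$, on $\hM$, with $\partial_\tau=JV$ along $F$. Substitute $t=\sigma\tau$. In the coordinates $(s,y)$ of $S_\C$, the map $E=\nu\circ\Psi$ reads
\[
s=\nu(m)+O(\tau),\qquad y=\tau\big(a(m)+\sigma\,d\nu(R_m)+O(\tau)\big).
\]
The rays of the vectors $a(m)$ run once around $\partial K_s$. Since $\theta_m(d\nu(R_m))=1$, the vector $d\nu(R_m)$ is transverse to $\partial K_s$ and points into $K_s$. So, for small $\tau_0$ and $\sigma_0$, the map $E$ lifts to an analytic diffeomorphism of $\{0\le\tau<\tau_0,\ |\sigma|<2\sigma_0\}$ onto an open subset of the blow-up of $S_\C$. On this set $|y|\asymp\tau$, and $E$ is holomorphic where $\tau>0$.

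Put $Y_0=\{|t|<\sigma_0\tau\}\subset Y$ and $U=\{|y|<\eta\}\subset S_\C$. Glue them by $E$ along $\{\tau<\tau_0\}\cap Y_0\cap E^{-1}(U)$. For small $\eta$ this set lies in $\{\tau<\tau_0/2\}$. The graph of the gluing map is then closed in $Y_0\times U$, so the result is a Hausdorff complex manifold $X$. It contains the admissible boundary $B=S\sqcup M$, with $X^+\cap Y_0=\{t>0\}$. By construction, Theorem~\ref{toODE} applied to $B$ returns $N$.

\smallskip
\emph{Step 3: uniqueness and maps.} Suppose that $N$ came from another admissible boundary, with blow-down map $b$. By the proof of Theorem~\ref{toODE}, $b$ extends holomorphically to a neighbourhood of $\hM$ in $F_\C$ and is constant along $\cD$. Near $F$ it equals $\iota\circ\nu$, where $\iota$ is the complexified inclusion of $S$, because the two maps agree on $F$. Thus $b\circ\Psi$ and $\iota$ fit together to a local biholomorphism near $B$. It is injective on the compact set $B$, hence near $B$, and it preserves the cones, hence the sides.

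Finally, let $h\colon N\to N'$ be a local isomorphism, and take $\theta=h^*\theta'$. The lift of $h$ to $F_\C$ preserves $\cD$ and commutes with the flows. It induces compatible local biholomorphisms on $Y$ and on $S_\C$.
\end{proof}

By uniqueness, every admissible boundary has the description just given. A \emph{collar} will mean a set $\{w\in X^+:\delta(w)<\delta_0\}$ with $\delta_0$ small.

\begin{lemma}\label{pot}
Let $B$ be an admissible boundary.
\begin{itemize}
\item[a)] On a collar there is a continuous function $\varrho\asymp\delta$ such that $-\varrho$ is psh.
\item[b)] Near $B$ there is a smooth strictly psh function $\varphi$, with $\varphi=0$ on $S$ and $\varphi<0$ on $M$.
\item[c)] There is a constant $A$ with the following property. Put $\Lambda=\{w\in X^+:d_S(w)\le A\,\delta(w)\}$. Every $w\in X^+\setminus\Lambda$ close to $B$ lies on a compact piece of complex curve in $X^+$, with boundary in $\Lambda$, along which $\delta\asymp\delta(w)$. The constants are independent of $w$.
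\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{MA}, the form $dd^c(-t)$ has exactly one nonzero eigenvalue at each point of the connected manifold $Y$. By~\eqref{levi}, this eigenvalue is positive at points of $M$ near the edge. So $-t$ is psh.

Choose a $1$-form $\alpha$ on $S$, positive on each $\overline{K_s}\setminus\{0\}$, and set
\[
\lambda=\alpha(y)-A_0|y|^2 .
\]
For large $A_0$ and small $\eta$, the function $-\lambda$ is strictly psh on $U$, and $\lambda\asymp|y|$ on $U\cap\overline{X^+}$.

\smallskip
a) Take $\kappa>0$ so small that $\kappa\lambda<t$ on $U\cap Y_0\cap\{t\ge\sigma_0\tau/2\}$. On a collar, define
\[
\varrho=t\ \text{ on }Y_0\setminus U,\qquad\varrho=\min(t,\kappa\lambda)\ \text{ on }Y_0\cap U,\qquad\varrho=\kappa\lambda\ \text{ on }U\setminus Y_0 .
\]
If the collar is thin, then $t<\kappa\lambda$ near $|y|=\eta$. So $\varrho$ is continuous and $-\varrho$ is psh.

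We have $\delta\le Ct$, since the $t$-lines have bounded speed, and $\delta\le d_S\le C\lambda$. Hence $\delta\le C\varrho$. In the other direction, $d\lambda$ is bounded. So is $dt$, up to the edge: there $\theta+i\,dt$ is, pointwise, the covector induced by the bounded form $\theta$ through the submersion $\nu$. Since $\varrho\to0$ at $B$, we obtain $\varrho\le C\delta$.

\smallskip
b) Reduce the structure group of the disc bundle $\hM$ smoothly to rotations, so that $|\zeta|^2$ is defined globally. For small $\epsilon>0$, a regularized maximum of $-\lambda$ and $\epsilon(|\zeta|^2-2)$ equals the first function near $S$ and the second near $|y|=\eta/2$. Continue it by the second function. This gives a negative function $\varphi_0$ on $M$, strictly subharmonic on each leaf. Extend $\varphi_0$ smoothly to a neighbourhood of $B$, keeping it equal to $-\lambda$ near $S$.

Choose compactly supported functions $\chi,\chi_1\ge0$ on $M$, with $\chi=1$ wherever $dd^c\varphi_0$ is not positive definite, and with $\chi_1=1$ on the support of $\chi$. Put
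\[
\varphi=\varphi_0-A_1\chi\,t+A_2\chi_1t^2 .
\]
On $T^cM$ we have $dd^c\varphi=dd^c\varphi_0+A_1\chi\,d\theta$. This is positive definite for large $A_1$, because $d\theta\ge0$ and $dd^c\varphi_0$ is positive on the kernel of $d\theta|_{T^cM}$. Along $M$, the last term of $\varphi$ contributes $2A_2\chi_1\,dt\wedge d^ct$. For large $A_2$ this makes $dd^c\varphi$ positive definite at all points of $B$.

\smallskip
c) Outside $\{0<t<\sigma_0\tau/2\}$, the points of a thin collar satisfy $\varrho\asymp d_S$. So they lie in $\Lambda$ if $A$ is large. If $w=(m,t)$ has $0<t<\sigma_0\tau(m)/2$, take the curve
\[
\{m'\in\Delta_{\pi(m)}:\ \tau(m')\ge2t/\sigma_0\}\times\{t\}.
\]
Its boundary lies in $\Lambda$, and $\delta\asymp\varrho\asymp t$ along it.
\end{proof}

We now quote the filling theorem of Rossi~\cite{Ro} and Andreotti--Siu~\cite{AS}.

\begin{theorem}\label{rossi}
Let $W$ be a complex manifold of dimension at least $3$, and let $\psi\colon W\to(c,\infty)$ be smooth, proper and strictly psh. For $c'>c$, the set $\{\psi>c'\}$ is the complement of a compact set $Q$ in a normal Stein space, in which all the sets $Q\cup\{c'<\psi\le c''\}$ are compact.
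\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Construct $B\subset X$ by Proposition~\ref{germ}. On a collar, the function $\varphi-\log\varrho$ is continuous and strictly psh, and it differs from $-\log\delta$ by a bounded amount. By Richberg's theorem there is a smooth function $\psi$ with the same properties. For large $c$, it is proper from $\{\psi>c\}$ to $(c,\infty)$. Let $\Omega$ be the Stein space provided by Theorem~\ref{rossi}.

Glue $\Omega$ to the open subset $\{\psi>c'\}\cup(X\setminus X^+)$ of $X$, along $\{\psi>c'\}$. The result is Hausdorff, since a sequence in the overlap which converges in $\Omega$ has $\psi$ bounded. In the glued space, $\Omega$ is relatively compact with boundary $B$. Finally, $\Omega$ is connected: a Stein space has no compact component of positive dimension, $B$ is connected, and $X^+$ is locally connected along $B$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
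\section{Proper Holomorphic Maps}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The boundary of a curved Lie ball is not smooth, and its smooth part has no point of finite D'Angelo type. We shall extend maps first at the edge, by a scaling argument of Pinchuk's kind, and then propagate the extension through the contact projective structure. We need a Hopf lemma which is uniform up to the edge.

\begin{lemma}\label{hopf}
If $v$ is a negative continuous psh function on a collar, then $v\le-c\,\delta$ near $B$, for some $c>0$.
\end{lemma}

\begin{proof}
Work in finitely many charts along $S$, and let $w=u+iy\in\Lambda$ be close to $S$. By~\eqref{scale}, the direction $y/|y|$ stays a definite distance inside $K_u$. So the half-disc
\[
\zeta\longmapsto u+\zeta\,y/|y|,\qquad|\zeta|\le r_0,\quad\im\zeta>0,
\]
lies in the collar, with $r_0$ independent of $w$. The middle thirds of the bounding semicircles stay in a fixed compact subset of the collar, on which $v\le-c_1<0$. Comparison with harmonic measure gives $v(w)\le-c_2|y|$. This proves the estimate on $\Lambda$. The maximum principle on the curves of Lemma~\ref{pot}\,c) gives it elsewhere.
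\end{proof}

\begin{theorem}\label{ext}
A proper holomorphic map $f\colon\Omega\to\Omega'$ between curved Lie balls extends to a local biholomorphism near $S$, with $f(S)\subset S'$ and $df(K_s)=K'_{f(s)}$.
\end{theorem}

\begin{proof}
The map $f$ is a finite branched covering. For a continuous psh function $v$ on a collar of $\Omega$, the function $f_*v(w')=\max_{f^{-1}(w')}v$ is therefore continuous and psh on a collar of $\Omega'$. Applying Lemma~\ref{hopf} to $-\varrho'\circ f$ and to $f_*(-\varrho)$, we get
\begin{equation}\label{comp}
\delta'\circ f\asymp\delta .
\end{equation}

\emph{Step 1: the edge goes to the edge.} Let $w_j=u_j+i\epsilon_je_j$, where $u_j\to s\in S$, $\epsilon_j\downarrow0$ and $e_j\to e\in K_s$. We claim that $\dist(f(w_j),S')\to0$. It suffices to prove this along a subsequence.

Choose independent real linear forms $l_1,l_2,l_3$, positive on $\overline{K_s}\setminus\{0\}$. Their imaginary parts are nonnegative on $\Omega$ near $s$. There we define the psh functions
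\[
g_j(w)=\prod_{k=1}^3\big|\,i+\epsilon_j^{-1}l_k(w-u_j)\big|^{-1}.
\]
Each factor is at most $1$, and
\[
g_j(w_j)\ge c_0>0,\qquad g_j(w)\le C\epsilon_j/|w-u_j| .
\]
For large $j$, the function $v_j=\max(g_j,c_0/2)$ thus extends by a constant to a psh function on $\Omega$.

We have $f_*v_j\ge c_0$ at $f(w_j)$. By Lemma~\ref{pot}\,c) in $\Omega'$, the maximum principle and~\eqref{comp}, there is a point $w_j'\in\Lambda'$ with $\delta'(w'_j)\asymp\epsilon_j$ and $f_*v_j(w_j')\ge c_0$. In particular $\dist(w_j',S')\to0$. Some preimage $u_j+\epsilon_j\xi_j$ of $w_j'$ satisfies $g_j\ge c_0$, so the $\xi_j$ are bounded. By~\eqref{comp} and~\eqref{scale}, a subsequence converges to a point $\xi_\infty$ of the \emph{open} tube $T_s$.

Consider $f_j(\xi)=f(u_j+\epsilon_j\xi)$. Each compact subset of $T_s$ is eventually in the domain of $f_j$, and its images approach $B'$. There is no nonconstant entire curve in $B'$, because on such a curve the bounded strictly psh function $\varphi'$ would be constant. By Brody's reparametrization lemma, a subsequence of the $f_j$ converges to a holomorphic map $f_\infty$ on $T_s$ with values in $B'$.

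The psh function $\varphi'\circ f_\infty$ is nonpositive and vanishes at $\xi_\infty$. Hence it vanishes identically, that is, $f_\infty(T_s)\subset S'$. Therefore $f(w_j)\to f_\infty(ie)\in S'$, as claimed.

\smallskip
\emph{Step 2: reflection.} Embed $S'$ analytically in some $\R^n$, and complexify to get a holomorphic embedding $\iota$ of a neighbourhood of $S'$ in $\C^n$. Take a small straight wedge at $s$ whose directions lie in a compact subset of $K_s$. By Step~1, $\iota\circ f$ is defined and bounded on it, and its imaginary part tends uniformly to $0$ at the edge of the wedge. By the reflection form of the edge-of-the-wedge theorem~\cite{Ru}, such a map extends holomorphically across the edge, with real values on it. So $f$ extends near $s$, and $f(S)\subset S'$.

\smallskip
\emph{Step 3: the differential.} Let $L=df_s\colon T_sS\to T_{s'}S'$, where $s'=f(s)$. Apply~\eqref{comp} and~\eqref{scale} along the rays $s+i\epsilon y$. We find that $LK_s\subset K'_{s'}$ and
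\[
\dist(Ly,\partial K'_{s'})\asymp\dist(y,\partial K_s),\qquad y\in K_s .
\]
If $L$ had a kernel, we could move $y$ to $\partial K_s$ without changing $Ly$, since $K_s$ contains no line. This contradicts the last estimate. So $L$ is invertible, and it maps $\partial K_s$ into $\partial K'_{s'}$. Hence $LK_s=K'_{s'}$.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{main}]
Let $h\colon N\to N'$ be a local isomorphism. By Proposition~\ref{germ}, it induces a local biholomorphism near $\partial\Omega$. The singular set of $\Omega'$ is compact and analytic, hence finite, so $\Omega'$ embeds as a closed subvariety of some $\C^n$. On a normal Stein space of dimension at least $2$, holomorphic functions extend across any compact set with connected complement (see~\cite{MP}). So our map extends to a holomorphic map $f_h\colon\Omega\to\Omega'$. It is proper, because it sends $\partial\Omega$ to $\partial\Omega'$. Its boundary values determine $h$.

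Conversely, let $f$ be proper. By Theorem~\ref{ext} and properness, $f$ is a local biholomorphism near $S$ which sends $S$ to $S'$ and $M$ to $M'$. It lifts to the blow-ups and gives a local diffeomorphism $F\to F'$. This preserves the fibres of $\nu$. It also preserves the fibres of $\pi$, since they are the boundaries of the Levi leaves. So it descends to a local diffeomorphism $h\colon N\to N'$ which preserves geodesics, and therefore contact planes. The coorientation is preserved because the cones are. The maps $f$ and $f_h$ agree on the totally real $3$-manifold $S$, hence near $S$, hence on all of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
The finiteness of $\pi_1(N)$ is proved in the Appendix. The equivalence of (i) and (ii) follows from Theorem~\ref{toODE} and Section~\ref{s-ode}. If (iii) holds, the proper map $\LL\to\Omega$ induces a local isomorphism $\R\PP^3\to N$, which gives (ii).

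Assume (ii). Then $N$ is flat. Its developing map $\widetilde N\to\R\PP^3$ lifts to a local diffeomorphism $\widetilde F\to F_0$ between the bundles of contact directions. This lift is bijective on the fibres of $\pi$. Along a leaf of $\cD$, its transverse derivative is a constant linear isomorphism which intertwines the maps $\ell$. Since $\ell$ embeds the leaves of $F$ and of $F_0$ as ovals, each leaf of $\cD$ in $\widetilde F$ covers a leaf in $F_0$.

It follows that every vector field on $F_0$ tangent to one of the two foliations lifts to a complete field. These fields are bracket generating. So for each $m\in F_0$ there is a family $g_a$, $a\in\R^4$, of compositions of their flows, such that $g_0$ is the identity and $a\mapsto g_a(m)$ is a local diffeomorphism at $0$. Lifting the $g_a$ shows that a neighbourhood of $m$ is evenly covered. Thus the developing map is a covering, and $N$ is a quotient of the $3$-sphere by a finite subgroup of $Sp(4,\R)$.

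A Legendrian great circle runs twice around its oval, so antipodal points of $\widetilde F$ have the same image in $F$. Hence this subgroup contains $-1$, and $N=\R\PP^3/\Gamma$. By Theorem~\ref{main}, $\Gamma$ acts faithfully on $\LL$ and there is a $\Gamma$-invariant proper map $\LL\to\Omega$. Its degree, computed near $M$, is $|\Gamma|$. Since $\Omega$ is normal, $\Omega\cong\LL/\Gamma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformations of the Lie Ball}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the stability theorem for holomorphic discs attached to a maximal totally real submanifold (\cite{Gl}; \cite[Theorems 3 and 4]{Le}). If the partial indices $j_k$ of the normal bundle of an embedded disc are all at least $-1$, then the linearized boundary problem is surjective. The nearby unparametrized attached discs then form a manifold of dimension $\sum(j_k+1)$, which persists and varies continuously under small deformations of the submanifold.

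\begin{proof}[Proof of Theorem~\ref{deform}(1)]
\emph{Step 1: the discs.} Along the boundary of the disc~\eqref{discs} with $U=I$, the tangent space of $S_0$ is
\[
Z_{11}\in i\R,\qquad Z_{12}\in i\zeta^{1/2}\R,\qquad Z_{22}\in i\zeta\R .
\]
The last direction is tangent to the disc. So the normal partial indices are $0$ and $1$, and the nearby attached discs form a $3$-manifold, which is the family~\eqref{discs} itself.

By compactness, for $S$ near $S_0$ we get a disc bundle $\pi\colon\hM\to N\cong\R\PP^3$ and a map $b\colon\hM\to\C^3$, holomorphic on the fibres, with $b(\partial\hM)\subset S$. It is as $C^\infty$-close as we wish to the corresponding map of the model. Since $S$ is analytic, the implicit function theorem is applied here to an analytic map between H\"older spaces of holomorphic discs. So the discs depend analytically on their parameters. Reflection in $S$ then shows that $b$ is analytic up to $\partial\hM$.

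For the model, $b$ lifts to an embedding into the blow-up which satisfies condition ii) of Definition~\ref{d-ball}. This property is open among maps sending $\partial\hM$ to the edge. So $M=b(\operatorname{int}\hM)$ is an embedded hypersurface satisfying ii), and $S\cup M$ bounds a domain $\Omega$ close to $\LL$.

\smallskip
\emph{Step 2: Levi degeneracy.} This is not an open condition, and it needs a separate argument. As in Step~2 of Theorem~\ref{toODE}, the complexification of $b$ is a submersion whose kernel is not vertical. Projecting this kernel gives a holomorphic map
\[
\mathsf G_q\colon\Delta_q\to\PP(T_qN\otimes\C)\cong\C\PP^2 .
\]
It equals $d\pi(T^{0,1}M)$ in the interior and is real on the boundary. By reflection it extends to $\C\PP^1$. The extension is uniformly close to that of the model, so it has degree $1$. It is thus an isomorphism onto a line $\PP(\cC_q\otimes\C)$, where $\cC_q\subset T_qN$ is a real plane.

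It follows that $T^cM=(d\pi)^{-1}\cC$. The distribution $\cC$ is close to the standard one, so it is contact. Hence $M$ has Levi rank $1$, with the discs as Levi leaves. It is $2$-nondegenerate because each $\mathsf G_q$ is an immersion. So $\partial\Omega$ is an admissible boundary. By Lemma~\ref{pot}\,a), $\Omega$ is pseudoconvex, and therefore a curved Lie ball.

\smallskip
\emph{Step 3: the hull.} The maximum principle, first on the discs and then on $\Omega$, shows that the polynomial hull of $S$ contains $\overline\Omega$. For the model, the inward radial field is transverse to $M$ uniformly up to the edge, and along the edge it points into the open wedge. These conditions persist, so $k\overline\Omega\subset\Omega$ for $0\le k<1$. Star-shaped domains are Runge (see~\cite{Ha}). So for each $k>1$ the pseudoconvex domain $k\Omega$ contains the polynomial hull of its compact subset $\overline\Omega$. Letting $k\to1$ shows that this hull is $\overline\Omega$.
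\end{proof}

\begin{proof}[Proof of Theorem~\ref{deform}(2)]
Carry out the construction of Proposition~\ref{germ} with the parameter $\epsilon$ included, and trivialize the resulting family smoothly near $B_0=\partial\LL$. We obtain complex structures $J_\epsilon$ on a fixed neighbourhood of $\partial\LL$ in $\C^3$, together with edges and disc families. All of these converge in $C^\infty$ to the standard ones as $\epsilon\to0$.

In this neighbourhood choose a shell $W\supset\partial\LL$ bounded by two smooth strongly convex hypersurfaces. Because the dimension is $3$, the shell satisfies condition $Z(1)$, and its $L^2$ Dolbeault cohomology in bidegree $(0,1)$ vanishes~\cite{Sh}. The subelliptic estimate implied by $Z(1)$ \cite{FK} holds with uniform constants for $J_\epsilon$ near $J_0$. So for small $\epsilon$ we have, with $C$ independent of $\epsilon$,
\[
\|\beta\|\le C\big(\|\bar\partial_\epsilon\beta\|+\|\bar\partial_\epsilon^*\beta\|\big)
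\]
for all $(0,1)$-forms $\beta$ in the domains of both operators. Indeed, otherwise Rellich's lemma would produce a nonzero harmonic form for $J_0$.

Let $w_1,w_2,w_3$ be the coordinates of $\C^3$. We can now solve $\bar\partial_\epsilon v_k=\bar\partial_\epsilon w_k$ with $\|v_k\|=O(\epsilon)$. By interior elliptic estimates, the $J_\epsilon$-holomorphic functions $w_k-v_k$ converge to $w_k$ in $C^\infty$ near $\partial\LL$. They embed a neighbourhood of $B_\epsilon$ in $\C^3$. The image of the edge is an analytic submanifold near $S_0$, and the images of the Levi leaves are attached discs near~\eqref{discs}. By local uniqueness, they are the discs constructed in part {\bf (1)}.
\end{proof}

Part {\bf (3)} is proved by the following example, in which everything is explicit.

\begin{example}
Write
\[
Z=\begin{pmatrix}w_1+iw_2&iw_3\\ iw_3&w_1-iw_2\end{pmatrix},
\]
so that $S_0=\{e^{i\phi}x:\ x\in\R^3,\ |x|=1\}$. Let $h$ be a small even analytic function on the unit sphere, and put
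\[
\Sigma=\{e^{h(x)}x:\ |x|=1\},\qquad\boxed{S_\Sigma=\{e^{i\phi}x:\ x\in\Sigma,\ \phi\in\R\}}\,.
\]
The Levi leaves of the resulting domain $\Omega_\Sigma$ are parametrized by the orthonormal pairs $(e_1,e_2)$ in $\R^3$. They are the discs
\[
\zeta\longmapsto\tfrac12\,e^{k(\zeta)}\big((1+\zeta)e_1+i(1-\zeta)e_2\big),
\]
where $k$ is the holomorphic function with $\im k(0)=0$ and $\operatorname{Re}k(e^{2i\phi})=h(e_1\cos\phi+e_2\sin\phi)$.

The domain $\Omega_\Sigma$ is bounded, circular, and contains the origin. Two such domains are biholomorphic only if they are linearly equivalent~\cite{BKU}. A linear equivalence $\Omega_\Sigma\to\Omega_{\Sigma'}$ maps edge to edge, so it sends real vectors to complex multiples of real vectors. It is therefore of the form $e^{i\phi}L$ with $L\in GL(3,\R)$ and $L\Sigma=\Sigma'$. Conversely, any such $L$ maps hull to hull. By Theorem~\ref{main},
\[
N_\Sigma\cong N_{\Sigma'}\quad\Longleftrightarrow\quad\Sigma'=L\Sigma\ \text{ for some }L\in GL(3,\R).
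\]
If $N_\Sigma$ is flat, then $N_\Sigma\cong\R\PP^3/\Gamma$ by the proof of Theorem~\ref{rigid}. Since $\pi_1(N_\Sigma)$ has order $2$, the group $\Gamma$ is trivial, and so $\Sigma$ is an ellipsoid. This finishes the proof of Theorem~\ref{deform}.\qed
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove that a Blaschke manifold has finite fundamental group. Fix a fibre $\gamma$ of $\nu$. Turning the initial direction of the closed geodesic $\pi(\gamma)$ through half a revolution gives a based homotopy to its reverse. So its class in $\pi_1(N)$ has order at most $2$.

Consider the closed $3$-manifold
\[
P=\{(m_1,m_2,m_3)\in\gamma\times F\times F:\ \pi(m_1)=\pi(m_2),\ \nu(m_2)=\nu(m_3)\},
\]
the map $e=\pi(m_3)\colon P\to N$, and the open set $P^\circ=\{m_1\ne m_2,\ m_2\ne m_3\}$. The complement of $P^\circ$ is mapped into $\pi(\gamma)$.

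The map $e$ is a local diffeomorphism on $P^\circ$. Indeed, moving $m_3$ alone produces the tangent to the geodesic $s=\nu(m_2)$. The quotient of $TN$ by this tangent is $T_sS/\ell(m_3)$. Since $m_1\ne m_2$, the variations of $(m_1,m_2)$ move $s$ in all directions of the plane $\ker\theta_{m_2}$. This plane does not contain $\ell(m_3)$, because a tangent line of an oval meets it only once.

Hence $e$ is a finite covering over the connected set $N\setminus\pi(\gamma)$, whose fundamental group surjects onto $\pi_1(N)$. So $e_*\pi_1(P^\circ)$ has finite index in $\pi_1(N)$.

Finally, $P^\circ$ fibres over $\gamma$ with contractible fibres, so $\pi_1(P^\circ)$ is cyclic. Along the square of a generator, we can orient the moving geodesic $\nu(m_2)$ and slide $m_3$ back to $m_2$. This deforms the image loop to $\pi(\gamma)$ traversed twice, which is contractible. Thus $e_*\pi_1(P^\circ)$ has order at most $2$, and $\pi_1(N)$ is finite.\qed

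\begin{thebibliography}{99}

\bibitem{AS} A. Andreotti, Y.-T. Siu, \emph{Projective embedding of pseudoconcave spaces}, Ann. Scuola Norm. Sup. Pisa {\bf 24} (1970), 231--278.

\bibitem{Be} E. Bedford, \emph{Stability of the polynomial hull of $T^2$}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 8} (1981), 311--315.

\bibitem{BKU} R. Braun, W. Kaup, H. Upmeier, \emph{On the automorphisms of circular and Reinhardt domains in complex Banach spaces}, Manuscripta Math. {\bf 25} (1978), 97--133.

\bibitem{Ch} S.-S. Chern, \emph{The geometry of the differential equation $y'''=F(x,y,y',y'')$}, Sci. Rep. Nat. Tsing Hua Univ. {\bf 4} (1940), 97--111.

\bibitem{FK} G. B. Folland, J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies {\bf 75}, Princeton, 1972.

\bibitem{Fo} D. J. F. Fox, \emph{Contact projective structures}, Indiana Univ. Math. J. {\bf 54} (2005), 1547--1598.

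\bibitem{Gl} J. Globevnik, \emph{Perturbation by analytic discs along maximal real submanifolds of $\C^N$}, Math. Z. {\bf 217} (1994), 287--316.

\bibitem{GN} M. Godli\'nski, P. Nurowski, \emph{Geometry of third-order ODEs}, arXiv:0902.4129.

\bibitem{GW} P. Gupta, C. U. Wawrzyniak, \emph{Stability of the hull(s) of an $n$-sphere in $\C^n$}, arXiv:2002.08699.

\bibitem{Ha} H. Hamada, \emph{Approximation properties on spirallike domains of $\C^n$}, Adv. Math. {\bf 268} (2015), 467--477.

\bibitem{HN} G. M. Henkin, R. G. Novikov, \emph{Proper mappings of classical domains}, in: Linear and Complex Analysis Problem Book, Lecture Notes in Math. {\bf 1043}, Springer, 1984, 625--627.

\bibitem{IZ} A. Isaev, D. Zaitsev, \emph{Reduction of five-dimensional uniformly Levi degenerate CR structures to absolute parallelisms}, J. Geom. Anal. {\bf 23} (2013), 1571--1605.

\bibitem{Le} C. LeBrun, \emph{Twistors, holomorphic disks, and Riemann surfaces with boundary}, arXiv:math/0508038.

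\bibitem{LM1} C. LeBrun, L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. {\bf 61} (2002), 453--535.

\bibitem{LM2} C. LeBrun, L. J. Mason, \emph{Zoll metrics, branched covers, and holomorphic disks}, arXiv:1002.2993.

\bibitem{LS} L. Lempert, R. Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. {\bf 290} (1991), 689--712.

\bibitem{MS} O. Makhmali, D. Sykes, \emph{Pre-K\"ahler structures and finite-nondegeneracy}, arXiv:2505.09467.

\bibitem{MN} J. Merker, P. Nurowski, \emph{Five-dimensional para-CR manifolds and contact projective geometry in dimension three}, arXiv:2006.15606.

\bibitem{MP} J. Merker, E. Porten, \emph{The Hartogs extension theorem on $(n-1)$-complete complex spaces}, arXiv:0704.3216.

\bibitem{Ro} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, in: Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 242--256.

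\bibitem{Ru} W. Rudin, \emph{Lectures on the edge-of-the-wedge theorem}, CBMS Regional Conf. Ser. in Math. {\bf 6}, Amer. Math. Soc., 1971.

\bibitem{Sh} M.-C. Shaw, \emph{The closed range property for $\bar\partial$ on domains with pseudoconcave boundary}, in: Complex Analysis, Trends Math., Birkh\"auser, 2010, 307--320.

\bibitem{SZ} D. Sykes, I. Zelenko, \emph{On geometry of $2$-nondegenerate CR structures of hypersurface type and flag structures on leaf spaces of Levi foliations}, Adv. Math. {\bf 413} (2023).

\end{thebibliography}

\end{document}
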